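# A shape theorem and Gumbel fluctuations for long-range percolation with $d<s<2d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider long-range percolation on $\mathbb Z^d$ with edge probabilities $p(x)\sim\beta|x|^{-s}$, where $d<s<2d$, and assume only that an infinite cluster exists. We prove an almost sure shape theorem for the graph-distance ball $B_n$. Its volume is asymptotic to a constant times its mean. After a deterministic rescaling, it converges to the density $\theta(1-e^{-|y|^{-s}})$, where $\theta$ is the percolation probability. We also show that the graph distance between points at separation $r$ has Gumbel fluctuations of order $(\log r)^{\Delta-1}$, where $\Delta=1/\log_2(2d/s)$. The fluctuations for different pairs of points are asymptotically independent.

## 1. Introduction

Fix $d\ge1$, $s\in(d,2d)$ and a norm $|\cdot|$ on $\mathbb R^d$. Let $p:\mathbb Z^d\to[0,1]$ satisfy $p(0)=0$, $p(x)=p(-x)$ and
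$$|x|^sp(x)\to\beta\in(0,\infty)\qquad\text{as }|x|\to\infty .$$
Each edge $\{x,y\}$ is open independently with probability $p(y-x)$. We assume that the cluster of the origin is infinite with probability $\theta>0$. There is then almost surely a unique infinite cluster $\mathcal C_\infty$ [6].

Let $D$ be the graph distance, and put
$$B_n=\{x:D(0,x)\le n\},\qquad V_n=|B_n|,\qquad v_n=\mathbb EV_n,$$
$$\alpha=s/d\in(1,2),\qquad \lambda=2/\alpha,\qquad \Delta=1/\log_2\lambda>1 .$$
In Trapman's interpretation [11], $B_n$ is the set infected in the first $n$ generations of a spatial epidemic. The basic questions are how large this set is, what it looks like, and when it reaches a distant point.

### 1.1 Previous results

Biskup [1] proved that for every $\varepsilon>0$,
$$\lim_{|x|\to\infty}\mathbb P\big((\log|x|)^{\Delta-\varepsilon}\le D(0,x)\le(\log|x|)^{\Delta+\varepsilon}\ \big|\ 0,x\in\mathcal C_\infty\big)=1. \tag{1.1}$$
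Trapman [11] proved $\log v_n\le n^{1/\Delta+o(1)}$ and deduced $V_n^{1/n}\to1$. When all nearest-neighbour edges are open, Biskup [2] showed that with high probability $B_n$ lies between the norm balls of radii $\exp(n^{1/\Delta\pm\varepsilon})$.

Under the same assumption, Biskup and Lin [3] showed that $D(0,x)\asymp(\log|x|)^\Delta$ in probability. For a continuum model they proved $D(0,ry)\sim\phi(r)(\log r)^\Delta$, with $\phi$ continuous and $\phi(r^\lambda)=\phi(r)$. They conjectured [3, Conjecture 1.5] that
$$D(0,ry)=\phi(r)(\log r)^\Delta+(1+o(1))\,\psi(r)(\log r)^{\Delta-1}\log|y| \tag{1.2}$$
for a positive continuous $\psi$ with the same periodicity.

The strongest lattice result I know is due to Biskup and Krieger [4]. They proved the first-order asymptotic $\phi(r)(\log r)^\Delta$ when all nearest-neighbour edges are open and $\beta$ avoids a countable set. They also showed that $\phi$ is not constant for large $\beta$. They ask for an extension to general percolating models, and they call a shape theorem "the ultimate goal" of this line of work [4, §2.2].

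These results concern only the leading order of $\log V_n$. The same is true of Hutchcroft's theorem [9] that almost sure and expected exponential growth rates agree on quasi-transitive graphs. A shape theorem needs $V_n$ up to a factor $1+o(1)$.

### 1.2 New results

Put
$$\Psi(t)=1-e^{-t},\qquad \kappa=\int_{\mathbb R^d}\Psi(|y|^{-s})\,dy,\qquad R_n=\Big(\frac{v_n}{\theta^2\kappa}\Big)^{1/d}.$$

**Theorem 1 (shape theorem).** *Almost surely on $\{0\in\mathcal C_\infty\}$, we have $V_n/v_n\to1/\theta$ and*
$$\frac1{R_n^d}\sum_{x\in B_n}\delta_{x/R_n}\ \longrightarrow\ \theta\big(1-e^{-|y|^{-s}}\big)\,dy$$
*weakly, as finite measures on $\mathbb R^d$.*

So the limit shape is a density with no sharp front, and its level sets are spheres of the norm. The next theorem describes the scale $R_n$.

**Theorem 2 (growth).** *There is a concave, strictly increasing function $F:[0,\infty)\to[0,\infty)$, continuously differentiable on $(0,\infty)$ and satisfying $F(2t)=\lambda F(t)$, with the following properties.*

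*(a) The difference $F(n)-\log v_n$ is $O(\log n)$ and tends to $+\infty$.*

*(b) $v_{\lfloor n+t/F'(n)\rfloor}/v_n\to e^t$, uniformly for $t$ in compact subsets of $\mathbb R$.*

For $r>1$ let $L(r)=F^{-1}(d\log r)$, and define $\phi$ and $\psi$ by
$$L(r)=\phi(r)(\log r)^\Delta,\qquad rL'(r)=\psi(r)(\log r)^{\Delta-1}.$$
Since $L(r^\lambda)=2L(r)$, both functions are invariant under $r\mapsto r^\lambda$. Both are positive and continuous, and $\phi$ is $C^1$. Let $m(r)=\min\{n:R_n\ge r\}$.

**Theorem 3 (distances).** *Let $y_1,\dots,y_k\in\mathbb R^d$ be distinct, and let $x_i=x_i(r)\in\mathbb Z^d$ satisfy $x_i/r\to y_i$ as $r\to\infty$. Conditionally on $x_1,\dots,x_k\in\mathcal C_\infty$,*
$$\left(\frac{D(x_i,x_j)-m(r)}{\psi(r)(\log r)^{\Delta-1}}\right)_{i<j}\ \Longrightarrow\ \Big(\log|y_i-y_j|+\frac1s\log\mathcal E_{ij}\Big)_{i<j},$$
*where the $\mathcal E_{ij}$ are independent exponential variables of mean one. Moreover,*
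$$m(r)=\phi(r)(\log r)^\Delta+\chi(r)(\log r)^{\Delta-1},\qquad \chi(r)\to+\infty,\quad \chi(r)=O(\log\log r). \tag{1.3}$$

In particular, $D(0,x)/L(|x|)\to1$ in probability given $0,x\in\mathcal C_\infty$. This holds for every percolating model as above, with no exceptional values of $\beta$.

Theorem 3 also settles the lattice version of (1.2). The conjectured dependence on $y$ is correct. However, there is a random term of the same order, and a larger deterministic term that does not depend on $y$. We do not determine the exact order of $\chi$, or whether $\phi$ is non-constant for small $\beta$.

### 1.3 Method

A typical geodesic has a single edge that is much longer than the others. This suggests a self-consistent equation for the growth. Versions of that equation appear as upper bounds in [5, 11], heuristically in [8], and in the limit $\beta\to\infty$ in [4]. As a recursion for one sequence it is unstable: errors in the logarithm are multiplied by $\lambda>1$ at each doubling of $n$.

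We prove the equation for a single realisation. The ball around the origin is kept fixed, while the ball around the far endpoint is averaged. The resulting map is monotone and homogeneous of degree $1/\alpha<1$, so it contracts. Hence any two realisations grow in the same way.

Sections 2 and 3 find $v_n$ up to polynomial factors. Section 4 derives the equation. Sections 5, 6 and 7 prove Theorems 1, 2 and 3.

We use (1.1), uniqueness of $\mathcal C_\infty$, and the Harris and BK inequalities [7]. Constants $c,C>0$ depend only on the model and may change from line to line. A prime on a random object denotes an independent copy, and $\mathbb E'$ averages over that copy only. We write $f(n)=\log v_n$ and
$$\pi(\ell)=\sum_{|x|>\ell}p(x)\le C\ell^{d-s}\qquad(\ell\ge1).$$

## 2. A two-sided recursion

We have $v_1<\infty$, and the BK inequality gives $v_{i+j}\le v_iv_j$. In particular,
$$0\le f(n+1)-f(n)\le f(1). \tag{2.1}$$

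**Lemma 2.1.** *We have $\mathbb EV_n^2\le(n+1)v_n^2$. Consequently,*
$$\mathbb P(V_n\ge v_n/2)\ge\frac1{4(n+1)},\qquad \mathbb E\big[V_n^{1/\alpha}\big]\ge\frac{c\,v_n^{1/\alpha}}{n+1}. \tag{2.2}$$

*Proof.* We use the standard device of conditioning on a first open path. Enumerate the self-avoiding paths from $0$ to $x$ with at most $n$ edges. On $\{x\in B_n\}$, let $\Gamma_x$ be the first open one. Given $\Gamma_x=\gamma$, the edges outside $\gamma$ have the product law conditioned on a decreasing event.

Every point of $B_n$ is joined to a vertex of $\gamma$ by an open path that has at most $n$ edges and uses no edge of $\gamma$. The number of points so joined is an increasing function of the edges outside $\gamma$. Its unconditioned mean is at most $(n+1)v_n$. By Harris' inequality,
$$\mathbb E[V_n\mid\Gamma_x=\gamma]\le(n+1)v_n .$$
Multiply by $\mathbb P(\Gamma_x=\gamma)$ and sum over $\gamma$ and $x$. The Paley–Zygmund inequality then gives (2.2). ∎

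For a finite set $S$, let $B_i(S)$ be the set of vertices within graph distance $i$ of $S$, with $B_{-1}(S)=\emptyset$. The next lemma allows us to resample the configuration at an intermediate time.

**Lemma 2.2.** *For all $x$ and all $i,j\ge0$,*
$$\mathbb P\big(x\in B'_j(B_i(S))\big)\le(i+1)\,\mathbb P\big(x\in B_{i+j}(S)\big).$$

*Proof.* Let $\omega,\omega'$ be the two configurations. For $0\le k\le i$, let $\omega^k$ equal $\omega$ on the edges touching $B_{k-1}(S)$, and $\omega'$ elsewhere. The event $\{B_{k-1}(S)=K\}$ depends only on the edges touching $K$. Hence $\omega^k$ has law $\mathbb P$.

On the event in the lemma, let $k$ be minimal with $x\in B_j'(B_k(S))$. There is an $\omega'$-open path with at most $j$ edges from $x$ to $B_k(S)$. By minimality it avoids $B_{k-1}(S)$, so it is open in $\omega^k$. Every vertex of $B_k(S)$ is within distance $k$ of $S$ in $\omega^k$. Thus $x$ is within distance $i+j$ of $S$ in $\omega^k$. A union bound over $k$ finishes the proof. ∎

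**Lemma 2.3.** *For all $n\ge0$,*
$$\Big|\alpha f(n)-\max_{i+j=n}\big(f(i)+f(j)\big)\Big|\le C\log(n+2). \tag{2.3}$$

*Proof.* The upper bound is Trapman's argument [11, Lemma 3.1]. Let $n\ge1$ and $M=\max_{i+j=n}v_iv_j$. A path with at most $n$ edges from $0$ to a point $x$ with $|x|>n\ell$ contains an edge longer than $\ell$. By the BK inequality,
$$v_n\le C(n\ell)^d+n\pi(\ell)M .$$
Taking $\ell=M^{1/s}$ gives $v_n\le Cn^dM^{1/\alpha}$.

For the lower bound, take three independent configurations. Two applications of Lemma 2.2 give
$$\mathbb E\big|B_j''(B_1'(B_i))\big|\le2(i+1)v_{i+j+1}.$$
A point $x$ belongs to the set on the left exactly when $B_1'(B_i)$ meets $B_j''(\{x\})$. Condition on $B_i=S$ and $B_j''(\{x\})=x+T$, and put $N=|S||T|$. The conditional probability is at least
$$\Psi\Big(\sum_{a\in S,\,b\in T}p(x+b-a)\Big)\ \ge\ \frac1N\sum_{a\in S,\,b\in T}\Psi\big(Np(x+b-a)\big),$$
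by concavity of $\Psi$. (If $S$ meets $x+T$, the probability is one.)

The law of $(S,T)$ does not depend on $x$. The sum of the right side over $x$ is $\sum_x\Psi(Np(x))\ge cN^{1/\alpha}$. Therefore
$$2(i+1)v_{i+j+1}\ge c\,\mathbb E\big[V_i^{1/\alpha}\big]\,\mathbb E\big[V_j^{1/\alpha}\big].$$
Now apply (2.2) and (2.1). ∎

## 3. The mean volume up to polynomial factors

**Proposition 3.1.** *There is a concave, strictly increasing $F:[0,\infty)\to[0,\infty)$ such that $F(2t)=\lambda F(t)$ and*
$$f(n)=F(n)+O(\log(n+2)).$$

*Proof.* Let $h(t)=C\log(t+2)$ be the error term in (2.3). By subadditivity, $f(n)/n$ has a finite limit $a$. Then (2.3) gives $\alpha a=a$, so $f(n)=o(n)$. Also $f$ is unbounded, because $\theta>0$.

Let $\hat f$ be the least concave majorant of $f$ on $[0,\infty)$. Call an integer $i$ a *contact point* if $\hat f(i)=f(i)$. Since $f$ is unbounded and $o(n)$, the contact points form an unbounded set containing $0$. The function $\hat f$ is affine between consecutive contact points.

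By (2.3), for all integers $n\ge0$,
$$\alpha f(n)\le2\hat f(n/2)+h(n),\qquad 2f(n)\le\alpha\hat f(2n)+h(2n).$$
Both right sides are concave in $n$, so we may replace $f$ by $\hat f$ on the left. This gives
$$|\alpha\hat f(2t)-2\hat f(t)|\le h(2t)\qquad(t\ge0). \tag{3.1}$$
By telescoping, $F(t)=\lim_m\lambda^{-m}\hat f(2^mt)$ exists and $|F-\hat f|\le Ch$. The function $F$ is concave and nondecreasing, and $F(2t)=\lambda F(t)$.

Next we bound $e(n)=\hat f(n)-f(n)\ge0$. Let $i$ be a contact point nearest to $n/2$, and let $j=n-i$. Then $0\le i,j\le n$. There is no contact point strictly between $i$ and $j$, so $\hat f(i)+\hat f(j)=2\hat f(n/2)$. By (2.3) and (3.1),
$$\alpha f(n)\ge2\hat f(n/2)-e(j)-h(n)\ge\alpha\hat f(n)-e(j)-2h(n).$$
Thus $\alpha e(n)\le e(j)+2h(n)$. Maximising over $n\le N$ gives $\max_{n\le N}e(n)\le2h(N)/(\alpha-1)$.

Finally, (1.1) and Harris' inequality give $v_n\ge cr^d$ for $n=\lceil(\log r)^{\Delta+1}\rceil$ and $r$ large. So $v_n$ is not polynomially bounded, and $F\not\equiv0$. By scaling $F$ is unbounded, so by concavity it is strictly increasing. ∎

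*Remark.* In [1], (1.1) is formulated for $p<1$. If $p(x)=1$ for some $x$, apply it to $\min(p,1-\varepsilon)$, which only decreases $v_n$. This kernel percolates for small $\varepsilon$. For $d=1$ this follows from [10], applied on $x\mathbb Z$. For $d\ge2$, use anisotropic bond percolation [7] on $x\mathbb Z+y\mathbb Z$, where $y$ is not parallel to $x$ and $p(y)>0$.

Concavity and scaling give
$$F(t)\asymp t^{1/\Delta},\qquad F(t)+F(t')\le\alpha F(t+t'),\qquad \sup_{t>0}\frac{F(2t/3)}{F(t)}<1. \tag{3.2}$$
Also $F(t')/F(t)\to1$ uniformly as $t'/t\to1$, and the one-sided derivatives of $F$ are of order $t^{1/\Delta-1}$. Every power of $n$ is $v_n^{o(1)}$.

## 4. One long edge

Let $T_n=\sum_{i+j+k\le n}v_iv_jv_k$. If $k$ is the largest of the three indices, then $i+j\le2n/3$, and (3.2) gives
$$F(i)+F(j)+F(k)\le\alpha F(i+j)+F(k)\le(\alpha-1)F(2n/3)+\alpha F(n).$$
Hence there is $\delta\in(0,1)$ such that $T_n\le v_n^{2\alpha-1-3\delta}$ for large $n$. Set
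$$\ell_n=v_n^{(1-\delta)/d},\qquad \rho_n=v_n^{(1-\delta/2)/d}.$$
Then $n\ell_n=o(\rho_n)$, $\rho_n=o(R_n)$ and $\pi(\ell_n)\le Cv_n^{1-\alpha+\delta}$. It follows that
$$\pi(\ell_n)T_n\le Cv_n^{\alpha-2\delta},\qquad \pi(\ell_n)^2T_n\le Cv_n^{1-\delta}. \tag{4.1}$$

Fix a large $n$. Call an edge *long* if its length exceeds $\ell_n$, and let $\tilde D$ be the graph distance after deleting the long edges. Let $Q_n(x)=\{z:|z-x|\le n\ell_n\}$. Let $\mathcal G_n(x)$ be the $\sigma$-field generated by the edges with both endpoints in $Q_n(x)$.

For $|x-y|>\rho_n$, the sets $Q_n(x)$ and $Q_n(y)$ are disjoint. Define
$$\tilde\Lambda_n(x,y)=\#\{(a,b):\tilde D(x,a)+\tilde D(y,b)\le n-1\}.$$
These pairs lie in $Q_n(x)\times Q_n(y)$ and are determined by $\mathcal G_n(x)\vee\mathcal G_n(y)$. Let $Y_n(x,y)$ be the event that $\{a,b\}$ is open for at least one of them.

Using two independent configurations, define also
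$$\Lambda_n=\#\{(a,b):D(0,a)+D'(0,b)\le n-1\}.$$
Let $\tilde\Lambda_n\le\Lambda_n$ be the same count with the long edges deleted from both.

**Lemma 4.1.** *The following hold for large $n$ and $|x-y|>\rho_n$.*

*(a) We have $Y_n(x,y)\subset\{D(x,y)\le n\}$. The probability $z_n(y-x)$ of the difference of these events satisfies*
$$\sum_{|x|>\rho_n}z_n(x)\le Cv_n^{1-\delta},\qquad z_n(x)\le Cv_n^{\alpha-\delta}|x|^{-s}.$$

*(b) Given all edges except those between $Q_n(x)$ and $Q_n(y)$, the probability of $Y_n(x,y)$ is*
$$(1+o(1))\,\Psi\big(\beta|x-y|^{-s}\tilde\Lambda_n(x,y)\big).$$
*The $o(1)$ is uniform in $x$, $y$ and the configuration.*

*(c) $\mathbb E[\Lambda_n-\tilde\Lambda_n]\le Cv_n^{\alpha-\delta}$.*

*Proof.* (a) The inclusion is clear. If $D(x,y)\le n$, a geodesic contains an edge of length at least $|x-y|/n>\ell_n$. If $Y_n(x,y)$ fails, the geodesic contains a second long edge. Removing these two edges leaves three disjoint paths with at most $n$ edges in total.

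Apply the BK inequality. Summing over the endpoint gives the bound $\pi(\ell_n)^2T_n$. For a fixed endpoint, bound the probability of the edge of length at least $|x-y|/n$ by $C(n/|x-y|)^s$. Summing over the displacements of the other four pieces gives $C(n/|x-y|)^s\pi(\ell_n)T_n$. Now use (4.1).

(b) The pairs $(a,b)$ are distinct edges, and each has length $|x-y|+O(n\ell_n)$. So each is closed with probability $\exp(-(1+o(1))\beta|x-y|^{-s})$. Finally, $\Psi((1+o(1))t)=(1+o(1))\Psi(t)$ uniformly in $t\ge0$, by concavity.

(c) If $(a,b)$ is counted by $\Lambda_n$ but not by $\tilde\Lambda_n$, one of the two geodesics contains a long edge. Removing it leaves three paths with at most $n$ edges in total. The BK inequality and independence bound the expectation by $2\pi(\ell_n)T_n$. ∎

For $x\ne0$, define the following functions of the unprimed configuration:
$$q_n(x)=\mathbb E'\,\Psi\big(\beta|x|^{-s}\Lambda_n\big),\qquad \Phi_n=\kappa\,\mathbb E'\big[(\beta\Lambda_n)^{1/\alpha}\big].$$

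**Proposition 4.2.** *There are $\eta\in(0,1)$ and deterministic $\varepsilon_n\to0$ such that, for large $n$ and each deterministic $h:\mathbb Z^d\to[0,1]$,*
$$\Big|\sum_{x\in B_n}h(x)-\sum_{x\ne0}h(x)q_n(x)\Big|\le\varepsilon_n\Phi_n+X_{n,h}, \tag{4.2}$$
$$|V_n-\Phi_n|\le\varepsilon_n\Phi_n+X_n. \tag{4.3}$$
*Here $X_{n,h}$ and $X_n$ are nonnegative random variables with means at most $v_n^{1-2\eta}$.*

*Proof.* Call an error *negligible* if its $L^1$ norm is $O(v_n^{1-c})$ for some $c>0$, uniformly in $h$.

The terms with $|x|\le\rho_n$ are negligible in both sums. By Lemma 4.1(a), we may then replace the first sum by
$$Z=\sum_{|x|>\rho_n}h(x)\mathbf 1_{Y_n(0,x)}.$$
Given $\mathcal G_n(0)$, the event $Y_n(0,x)$ depends only on the edges inside $Q_n(x)$ and those between $Q_n(0)$ and $Q_n(x)$. So $Y_n(0,x)$ and $Y_n(0,y)$ are conditionally independent when $|x-y|>2n\ell_n$. Hence
$$\mathbb E\operatorname{Var}(Z\mid\mathcal G_n(0))\le C(n\ell_n)^dv_n=Cn^dv_n^{2-\delta},$$
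and $Z-\mathbb E[Z\mid\mathcal G_n(0)]$ is negligible. By Lemma 4.1(b) and translation invariance,
$$\mathbb E[Z\mid\mathcal G_n(0)]=(1+o(1))\sum_{|x|>\rho_n}h(x)\,\mathbb E'\,\Psi\big(\beta|x|^{-s}\tilde\Lambda_n\big).$$

Let $G(t)=\sum_{x\ne0}\Psi(t|x|^{-s})$. Riemann sums show that $G(t)\sim\kappa t^{1/\alpha}$ as $t\to\infty$. Also $G(t)\le Ct^{1/\alpha}$ for all $t\ge0$. Since $\Psi$ is subadditive, replacing $\tilde\Lambda_n$ by $\Lambda_n$ causes an error whose $L^1$ norm is at most
$$C\,\mathbb E\,G\big(\beta(\Lambda_n-\tilde\Lambda_n)\big)\le Cv_n^{1-\delta/\alpha},$$
by Jensen's inequality and Lemma 4.1(c). This is negligible.

Finally, splitting according to whether $\Lambda_n\le v_n^{\alpha/2}$ gives
$$\sum_{x\ne0}q_n(x)=\mathbb E'G(\beta\Lambda_n)=(1+o(1))\Phi_n+O(v_n^{1/2}).$$
This proves (4.2). Taking $h\equiv1$ gives (4.3). ∎

By Markov's inequality, $\mathbb P(X_n>v_n^{1-\eta})\le v_n^{-\eta}$. So for every $K$,
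$$\mathbb P\big(X_n>v_n^{1-\eta}\text{ for some }n\ge N\big)=o(N^{-K}). \tag{4.4}$$
The same holds for $X_{n,h_n}$, for any deterministic sequence $h_n$.

## 5. The shape theorem

For nonnegative nondecreasing sequences $U,W$, with $U_{-1}=W_{-1}=0$, put
$$\Lambda_n(U,W)=\sum_{j=0}^{n-1}(W_j-W_{j-1})\,U_{n-1-j},\qquad \Phi_n(U)=\kappa\,\mathbb E'\big[(\beta\Lambda_n(U,V'))^{1/\alpha}\big].$$
Then $\Lambda_n=\Lambda_n(V,V')$ and $\Phi_n=\Phi_n(V)$. The form $\Lambda_n(\cdot,\cdot)$ is symmetric, bilinear and monotone. It satisfies $\Lambda_n(U,W)\ge U_iW_j$ whenever $i+j=n-1$.

Subadditivity and concavity of $t^{1/\alpha}$ give, for $a,b\ge0$,
$$U_k\le aW_k+b\ \text{ for all }k<n\quad\Longrightarrow\quad\Phi_n(U)\le a^{1/\alpha}\Phi_n(W)+C(bv_n)^{1/\alpha}. \tag{5.1}$$

Call a nondecreasing sequence $U\ge1$ a *solution* if $\log U_n\sim F(n)$ and $U_n\sim\Phi_n(U)$.

**Lemma 5.1.** *Almost surely on $\{0\in\mathcal C_\infty\}$, the sequence $V$ is a solution.*

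*Proof.* By (4.3) and (4.4), it suffices to show that $\log V_n\sim F(n)$. The upper bound follows from Markov's inequality and the Borel–Cantelli lemma.

For the lower bound, fix $\varepsilon\in(0,\eta)$. Choose an integer $K$ such that $F((1+1/K)t)\le(1+\varepsilon)F(t)$ for all $t$. Let $N$ be a large multiple of $K$. By (2.2) and Harris' inequality, the event
$$V_j\ge v_j/2\quad\text{for }j=N,\ N+N/K,\ \dots,\ 2N-N/K$$
has probability at least $(8N)^{-K}$. By (4.4), with positive probability this event occurs and $X_n\le v_n^{1-\eta}$ for all $n\ge N$. We claim that then
$$\log V_n\ge(1-\varepsilon)F(n)\qquad\text{for all }n\ge N. \tag{5.2}$$

For $N\le n\le2N$, monotonicity gives $\log V_n\ge F(n)/(1+\varepsilon)-C\log n$, which suffices. For $n>2N$ we use induction. Let $i=\lfloor n/2\rfloor$ and $j=n-1-i$. We have $\Phi_n\ge cV_i^{1/\alpha}\,\mathbb E[V_j^{1/\alpha}]$. So (2.2) and the induction hypothesis give
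$$\log\Phi_n\ge\frac{2-\varepsilon}{\alpha}F(n/2)-C\log n=(1-\varepsilon/2)F(n)-C\log n .$$
Since $V_n\ge\Phi_n/2-v_n^{1-\eta}$, this proves (5.2) when $N$ is large.

The quantity $\liminf_n\log|B_n(\{x\})|/F(n)$ is constant on each cluster, and it is zero on finite clusters. By (5.2) and ergodicity, almost surely it is at least $1-\varepsilon$ on some cluster. That cluster must be $\mathcal C_\infty$. Let $\varepsilon\downarrow0$. ∎

**Lemma 5.2.** *If $U$ and $W$ are solutions, then $U_n\sim W_n$ and $U_{n+1}\sim U_n$.*

*Proof.* Let $M_n=\max_{k\le n}U_k/W_k$. By (5.1), for $n\ge1$,
$$\frac{U_n}{W_n}\le C_0\frac{\Phi_n(U)}{\Phi_n(W)}\le C_0M_{n-1}^{1/\alpha},$$
where $C_0$ depends on $U$ and $W$. Hence $M_n\le\max(M_0,C_0M_n^{1/\alpha})$, so $M_n$ is bounded.

Let $M=\limsup U_n/W_n<\infty$. For any $a>M$ there is $b$ with $U\le aW+b$. Since $v_n^{1/\alpha}=o(W_n)$, (5.1) gives $M\le a^{1/\alpha}$. Thus $M\le M^{1/\alpha}$, and so $M\le1$. By symmetry, $U_n\sim W_n$.

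Let $U^+_n=U_{n+1}$. Then
$$\Lambda_{n+1}(U,V')=\Lambda_n(U^+,V')+U_0(V'_n-V'_{n-1}),$$
so $\Phi_{n+1}(U)=\Phi_n(U^+)+O(v_n^{1/\alpha})$. Hence $U^+$ is a solution, and $U_n^+\sim U_n$. ∎

**Proof of Theorem 1.** By Lemma 5.1 a solution exists. Fix a deterministic one, $w$. The two lemmas give
$$V_n/w_n\to I:=\mathbf 1\{0\in\mathcal C_\infty\}\quad\text{almost surely}.$$

*Comparison with the mean.* The variable $M=\sup_nV_n/w_n$ is almost surely finite. By (4.3) and (5.1), $V_n\le CM^{1/\alpha}w_n+X_n$ for all $n\ge n_0$, with $n_0$ deterministic. Therefore
$$M\le V_{n_0}+CM^{1/\alpha}+\sum_{n\ge n_0}X_n/w_n .$$
The series has finite mean, because $w_n=v_n^{1+o(1)}$. Since $CM^{1/\alpha}\le M/2+C'$, we get $\mathbb EM<\infty$. Dominated convergence gives $v_n/w_n\to\theta$. Thus
$$V_n/v_n\to I/\theta\quad\text{a.s.},\qquad v_{n+1}\sim v_n. \tag{5.3}$$

*The number of pairs.* Put $\bar\Lambda_n=\Lambda_n(v,v)$. Taking $i,j$ within $1$ of $n/2$ shows that $\bar\Lambda_n\ge v_n^{\alpha-o(1)}$, so $v_n=o(\bar\Lambda_n)$. By (5.3), for each $\varepsilon>0$ there is a random $b<\infty$ such that $|V_k-Iv_k/\theta|\le\varepsilon v_k+b$ for all $k$, and likewise for $V'$. Hence
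$$|\Lambda_n(V,V')-(I/\theta)\Lambda_n(v,V')|\le\varepsilon\Lambda_n(v,V')+bV_n',$$
$$|\Lambda_n(v,V')-(I'/\theta)\bar\Lambda_n|\le\varepsilon\bar\Lambda_n+bv_n .$$
It follows that $\Lambda_n/\bar\Lambda_n\to II'/\theta^2$ almost surely. This ratio is at most $CMM'$, so dominated convergence applies under $\mathbb E'$. On $\{I=1\}$ we obtain
$$v_n/\theta\sim V_n\sim\Phi_n\sim\kappa\theta\,\big(\beta\bar\Lambda_n/\theta^2\big)^{1/\alpha}.$$
By the definition of $R_n$, this says that
$$R_n^s\sim\beta\bar\Lambda_n/\theta^2,\qquad\text{and hence}\qquad \beta\Lambda_n/R_n^s\to II'\quad\text{a.s.} \tag{5.4}$$

*The profile.* Work on $\{I=1\}$. Since $\Psi$ is $1$-Lipschitz, for each $\varepsilon>0$,
$$\sup_{|x|\ge\varepsilon R_n}\big|q_n(x)-\theta\Psi(|x/R_n|^{-s})\big|\le\varepsilon^{-s}\,\mathbb E'\big|\beta\Lambda_n/R_n^s-I'\big|\to0 .$$
Let $g:\mathbb R^d\to[0,1]$ be continuous with compact support. Apply (4.2) and (4.4) with $h_n(x)=g(x/R_n)$. Almost surely,
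$$R_n^{-d}\sum_{x\in B_n}g(x/R_n)\to\theta\int g(y)\Psi(|y|^{-s})\,dy .$$
A countable family of such $g$ gives vague convergence. By (5.3) the total mass $V_n/R_n^d$ tends to $\theta\kappa$, which is the mass of the limit. So the convergence is weak. ∎

## 6. Regularity of the growth

This section is deterministic. For real $t$, put $v(t)=v_{\lfloor t\rfloor}$ if $t\ge0$ and $v(t)=0$ if $t<0$. Let $f(t)=\log v(t)$, $\sigma_i=v_i-v_{i-1}$ and
$$A(t)=\sum_{i+j\le t}\sigma_i\sigma_j=\sum_{i\ge0}\sigma_i\,v(t-i).$$
For $t\ge0$ we have $f(t)=F(t)+O(\log(t+2))$ and $A(t)=\bar\Lambda_{\lfloor t\rfloor+1}$. By (5.3) and (5.4), there is $c_*>0$ such that
$$v(t)^\alpha\sim c_*A(t)\qquad(t\to\infty). \tag{6.1}$$
Since $A(t+t')\ge v(t)v(t')$, it follows that
$$\alpha f(t+t')\ge f(t)+f(t')-C. \tag{6.2}$$
Iterating (6.2) with $t=t'$, and using $F(t)=\lim_m\lambda^{-m}f(2^mt)$, gives
$$f\le F+C. \tag{6.3}$$

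**Lemma 6.1.** *$F$ is continuously differentiable on $(0,\infty)$.*

*Proof.* By concavity it suffices to exclude corners. Suppose that at $t_0>0$ the right derivative $b_1$ is smaller than the left derivative $b_2$. Note that $b_1>0$. Constants in this proof may depend on $t_0$. Define
$$g_m(x)=f(2^mt_0+\alpha^mx)-\lambda^mF(t_0).$$
We have $F(2^mt_0+\alpha^mx)=\lambda^mF(t_0+\lambda^{-m}x)$. So (6.3) and concavity give
$$g_m(x)\le\min(b_1x,b_2x)+C. \tag{6.4}$$
Let $\mu_m$ be the measure with $\mu_m((-\infty,x])=e^{g_m(x)}$. Then (6.1) gives, uniformly in $m$ and $x$,
$$e^{\alpha g_{m+1}(x)}\asymp(\mu_m\otimes\mu_m)\{(z,z'):z+z'\le\alpha x\}=\int e^{g_m(\alpha x-z)}\mu_m(dz). \tag{6.5}$$

*Step 1: a lower bound at one point.* Let $b=(b_1+b_2)/2$ and $H_m=\sup_xe^{g_m(x)-bx}$. By (6.4), $e^{g_m(x)-bx}\le\min(H_m,Ce^{-c|x|})$. Hence
$$\int e^{-bz}\mu_m(dz)=b\int e^{g_m(x)-bx}\,dx\le CH_m^{\alpha/2}.$$
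By (6.5), $H_{m+1}^\alpha\le CH_m^{1+\alpha/2}$. That is,
$$\log H_{m+1}\le\nu\log H_m+C_1,\qquad \nu=\frac1\alpha+\frac12>1 .$$
If $\log H_m<-C_1/(\nu-1)$ for some $m$, then $\log H_m\to-\infty$ exponentially fast. This is impossible, because $\log H_m\ge g_m(0)\ge-C(m+1)$. So $\inf_mH_m>0$.

By (6.4), the supremum defining $H_m$ may therefore be restricted to a fixed bounded interval. Since $g_m$ is nondecreasing, there is $x_*>0$ with $g_m(x_*)\ge-C$ for all $m$.

*Step 2: a lower bound on a half-line.* Put $\bar x=x_*/(\alpha-1)$, so that $\alpha(\bar x+y)=x_*+(\bar x+\alpha y)$. By (6.2) and Step 1,
$$\alpha g_{m+1}(\bar x+y)\ge g_m(\bar x+\alpha y)-C .$$
Iterating gives, for $k\le m$,
$$g_m(\bar x+y)\ge\alpha^{-k}g_{m-k}(\bar x+\alpha^ky)-C .$$
Fix $y>0$ and take $k=\lfloor\sqrt m\rfloor$. Then $\lambda^{k-m}\alpha^k\to0$ and $m\alpha^{-k}\to0$. By Proposition 3.1 and the definition of $b_1$,
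$$g_{m-k}(\bar x+\alpha^ky)=(b_1+o(1))\alpha^ky+O(m).$$
Thus $\liminf_mg_m(\bar x+y)\ge b_1y-C$, with $C$ independent of $y$.

*Step 3: contradiction.* By Step 2 and (6.4), there are $c_2,C_2>0$ such that, for each $x>\bar x$ and all large $m$,
$$c_2e^{b_1x}\le\mu_m((-\infty,x])\le C_2e^{b_1x}.$$
Fix $K>\bar x$ with $c_2e^{b_1K}\ge C_2+1$. For each $j\ge1$ and all large $m$, we then have $\mu_m((jK,(j+1)K])\ge e^{b_1jK}$.

Fix an integer $N$ and take $\alpha x=(N+2)K$ in (6.5). Sum over the products of intervals with indices $j+j'=N$. For large $m$, this and (6.4) give
$$c(N-1)e^{b_1NK}\le e^{\alpha g_{m+1}(x)}\le Ce^{b_1(N+2)K}.$$
This is false for large $N$. ∎

By scaling, $F'(2t)=F'(t)/\alpha$. Lemma 6.1 therefore gives $F'(t')/F'(t)\to1$ uniformly as $t'/t\to1$.

**Lemma 6.2.** *As the real number $n$ tends to infinity, $f(n+t/F'(n))-f(n)\to t$, uniformly for $t$ in compact sets.*

*Proof.* First let $t\in[-T,0]$, and put $h=t/F'(n)\le0$. Let $K=\lfloor\sqrt{\log n}\rfloor$. Then $\log n=o(\alpha^K)$, and $C^K=n^{o(1)}$ for every $C$. All estimates below are uniform in $t$ and in $0\le k\le K$.

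Let $\tau_k$ be the tangent line to $F$ at $2^{-k}n$. Its slope is $\alpha^kF'(n)$, and scaling gives
$$\tau_{k+1}(y)+\tau_{k+1}(y')=\alpha\,\tau_k(y+y'). \tag{6.6}$$
Define
$$J_k=\{y\ge0:\tau_k(y)-F(y)\le4^k\log^2n\}.$$

We claim that, uniformly for $y\in J_k$,
$$y\asymp2^{-k}n,\qquad F(y+h)-F(y)=\alpha^k(t+o(1)). \tag{6.7}$$
To prove this, consider $\mathcal B(u,z)=F(u)+F'(u)(z-u)-F(z)\ge0$ on $[1,2]\times[0,\infty)$. It is continuous. Since $F(z)\asymp z^{1/\Delta}$, it is positive at $z=0$ and tends to infinity as $z\to\infty$, uniformly in $u$. It vanishes only where $F'(z)=F'(u)$. By compactness and scaling, $\mathcal B(n,z)=o(F(n))$ therefore implies $z\asymp n$ and $F'(z)\sim F'(n)$.

For $y\in J_k$ we have $\mathcal B(n,2^ky)\le(4\lambda)^k\log^2n=n^{o(1)}$. So $y\asymp2^{-k}n$ and $F'(y)\sim\alpha^kF'(n)$. Since $|h|=O(n^{1-1/\Delta})=o(y)$, the claim (6.7) follows.

Now put
$$e_k=\sup_{y\in J_k}\big|f(y+h)-f(y)-\alpha^kt\big|.$$
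By (6.7) and Proposition 3.1, $e_K=o(\alpha^K)$. We show that
$$\alpha e_k\le e_{k+1}+o(1)\qquad(k<K). \tag{6.8}$$

Let $y\in J_k$, and compare the sums
$$A(y)=\sum_{0\le i\le y}\sigma_iv(y-i),\qquad A(y+h)=\sum_{0\le i\le y}\sigma_iv(y-i+h).$$
Call $i$ *bad* if $y-i\notin J_{k+1}$. In either sum the $i$th term is at most $v(i)v(y-i)$. By (6.3) and (6.6), the bad terms total at most
$$Cn\exp\big(\alpha\tau_k(y)-4^{k+1}\log^2n\big).$$
On the other hand, (6.1), (6.7) and Proposition 3.1 give
$$A(y)\ge A(y+h)\ge\exp\big(\alpha\tau_k(y)-\alpha4^k\log^2n-\alpha^{k+1}(T+1)-C\log n\big).$$
So the bad terms are an $o(1)$ fraction of each sum.

For every other $i$, the logarithm of $v(y-i+h)/v(y-i)$ is within $e_{k+1}$ of $\alpha^{k+1}t$. Hence
$$\Big|\log\frac{A(y+h)}{A(y)}-\alpha^{k+1}t\Big|\le e_{k+1}+o(1).$$
By (6.1), this is (6.8).

Iterating (6.8) gives $e_0\le\alpha^{-K}e_K+o(1)=o(1)$. Since $n\in J_0$, the lemma follows for $t\le0$. For $t>0$, apply this case at $n'=n+t/F'(n)$ and use $F'(n')\sim F'(n)$. ∎

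**Proof of Theorem 2.** By Proposition 3.1 and Lemmas 6.1 and 6.2, it remains only to show that $F-f\to\infty$. Let $a=F'(y)$. For fixed $N$, Lemma 6.2 gives, as $y\to\infty$,
$$A(2y)\ge\sum_{j=1}^N\Big[v\big(y+\tfrac ja\big)-v\big(y+\tfrac{j-1}a\big)\Big]v\big(y-\tfrac ja\big)\sim N(1-e^{-1})\,v(y)^2 .$$
Since $N$ is arbitrary, (6.1) gives $f(2y)-\lambda f(y)\to\infty$. Therefore
$$F(y)-f(y)=\sum_{m\ge0}\lambda^{-m-1}\big(f(2^{m+1}y)-\lambda f(2^my)\big)\to\infty .$$
∎

## 7. Distances

**Proof of Theorem 3.** Write $m=m(r)$. Since $R_{n+1}\sim R_n$, we have $R_m\sim r$, so $f(m)=d\log r+O(1)$. Hence $m\asymp L(r)\asymp(\log r)^\Delta$ and
$$F(m)-F(L(r))=F(m)-f(m)+O(1).$$
By Theorem 2(a), this tends to $+\infty$ and is $O(\log\log r)$. Between $L(r)$ and $m$ we have $F'\asymp(\log r)^{1-\Delta}$. The mean value theorem now gives (1.3).

In particular $m\sim L(r)$, so $rL'(r)=d/F'(L(r))\sim d/F'(m)$. Fix real numbers $t_{ij}$ and put $n_{ij}=\lfloor m+t_{ij}\,rL'(r)\rfloor$. By Theorem 2(b),
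$$R_{n_{ij}}/r\to e^{t_{ij}}. \tag{7.1}$$

Let $n_*=\max n_{ij}$ and $\mathcal G=\bigvee_i\mathcal G_{n_*}(x_i)$. Since $\rho_{n_*}=o(r)$, Lemma 4.1 applies to every pair $(x_i,x_j)$.

By part (a) of that lemma, $\{D(x_i,x_j)\le n_{ij}\}$ and $Y_{n_{ij}}(x_i,x_j)$ differ by an event of probability $o(1)$. Given $\mathcal G$, the events $Y_{n_{ij}}(x_i,x_j)$ depend on disjoint sets of edges, so they are independent. By part (b), the conditional probability that none of them occurs is
$$\prod_{i<j}\exp\big(-\beta|x_i-x_j|^{-s}\tilde\Lambda_{n_{ij}}(x_i,x_j)\big)+o(1). \tag{7.2}$$

The $\sigma$-fields $\mathcal G_n(0)$ increase and together generate the full $\sigma$-field. So there are $\mathcal G_n(0)$-measurable indicators $I_n(0)$ with $\mathbb P(I_n(0)\ne I)\to0$. Let $I_n(x)$ be their translates. For $|x-y|>\rho_n$, the triple $(\tilde\Lambda_n(x,y),I_n(x),I_n(y))$ has the same law as $(\tilde\Lambda_n,I_n(0),I_n'(0))$. By (5.4) and Lemma 4.1(c),
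$$\frac{\beta\tilde\Lambda_{n_{ij}}(x_i,x_j)}{R_{n_{ij}}^s}-\mathbf 1\{x_i,x_j\in\mathcal C_\infty\}\to0\quad\text{in probability}. \tag{7.3}$$

Let $\Omega_r=\{x_1,\dots,x_k\in\mathcal C_\infty\}$. By Harris' inequality, $\mathbb P(\Omega_r)\ge\theta^k$. Up to an event of probability $o(1)$, $\Omega_r$ equals the $\mathcal G$-measurable event $\{I_{n_*}(x_i)=1\text{ for all }i\}$. Combining (7.1), (7.2) and (7.3), we obtain
$$\mathbb P\big(D(x_i,x_j)>n_{ij}\text{ for all }i<j\ \big|\ \Omega_r\big)\to\prod_{i<j}\exp\big(-e^{st_{ij}}|y_i-y_j|^{-s}\big).$$
The right side is the probability that $\log|y_i-y_j|+\frac1s\log\mathcal E_{ij}>t_{ij}$ for all $i<j$. ∎
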